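# FINITE TIME BLOW-UP FOR AN UNFORCED SYSTEM OF COUPLED NAVIER–STOKES EQUATIONS WITH LOCAL ENERGY AND HELICITY LAWS

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we ask whether the local structure of the three-dimensional Navier–Stokes equations, together with their energy law, prevents singularities. We consider finitely many incompressible velocity fields, coupled through the usual convective term by a constant symmetric tensor. Such systems have the scaling, the Galilean invariance, the local energy identity and the helicity law of a single fluid. Using the idea of "Invariant Energy Quadratization", we construct one that has a backward self-similar solution of Leray's type. We then prove that the same system, with full viscosity and no force, blows up in finite time from smooth, compactly supported data.

## 1. Introduction

The regularity theory of the three-dimensional Navier–Stokes equations rests on a few structural facts. The energy law gives Leray's weak solutions [7], and its local form gives partial regularity [1]. Leray suggested that singularities might be self-similar. Nečas, Růžička and Šverák [11] excluded this for profiles in $L^3$, and Tsai [19] excluded it for profiles in $L^q$, $3<q<\infty$. To learn which facts a regularity proof must use, one looks for equations that share them and still blow up.

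Many such models have been studied. Those of Montgomery-Smith [10] and Gallagher and Paicu [5], and the complex solutions of Li and Sinai [8], have no positive energy. Scheffer's singular fields [14] solve only an inequality. Miller's model [9] is a nonlocal equation for the strain. The complex Ginzburg–Landau equation has the right scaling, an energy law and self-similar singularities [12, 4], but it is cubic and has neither transport nor pressure.

The strongest result in this direction is due to Tao [15], who proved blow-up for an averaged Navier–Stokes equation with the exact global energy law. His nonlinearity is built from Fourier multipliers, rotations and dilations, so it is nonlocal and the local energy identity is lost. Plecháč and Šverák [13] studied a local quadratic model with an energy law. They proved that its radial solutions are regular in dimensions up to four, and found numerical evidence of blow-up only in higher dimensions. This leaves the question whether a three-dimensional viscous model can blow up while keeping both the energy law and the local convective structure.

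The purpose of this paper is to answer this question affirmatively. The model has three properties: (i) its only nonlinearity is $(u\cdot\nabla)v$, and its only nonlocal term is the pressure; (ii) it obeys the local energy identity and the helicity law; (iii) it has a smooth solution of finite energy that blows up without forcing. The price is that the model has several velocity fields. To the best of our knowledge, no earlier model has all three properties.

Our tool is the idea behind the Invariant Energy Quadratization (IEQ) method, as used by Chen, Yang and Zhang [3] for smectic-A flows. There a nonlinear expression becomes a new unknown, its definition is replaced by its time derivative, and the enlarged system has a quadratic energy that retains its dissipation law. We apply this to the singular expression $(|x|^2+\kappa(1-t))^{-1}$. Its powers become new unknowns, and their derivatives are products of these unknowns. Each product can be written in many ways, and we use this freedom to make the nonlinearity conserve the sum of squares.

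Quadratization of ordinary differential equations is classical; see [2]. Energy-preserving quadratic systems were used by Tao [17] and Torres de Lizaur [18] to embed flows in high-dimensional Euler equations. The strategy of choosing a singular solution first, and a many-component nonlinearity afterwards, is due to Tao [16]. The new difficulty is that the nonlinearity is prescribed up to a constant tensor. Every auxiliary field must therefore be divergence free, satisfy its own viscous equation, and react back on the fields that it drives.

Section 2 presents the model, its balance laws and the main theorem. Section 3 constructs the self-similar solution. Section 4 passes to compactly supported data, and Section 5 contains some remarks.

## 2. Model

Let $c_{abc}$, $0\le a,b,c\le m$, be real constants such that

$$c_{abc}\ \text{is symmetric in all three indices},\qquad c_{0bc}=\delta_{bc}. \tag{2.1}$$

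For velocities $u^a$ and pressures $p^a$ on $\mathbb R^3$, we consider

$$\partial_tu^a+\sum_{b,c}c_{abc}(u^b\cdot\nabla)u^c+\nabla p^a=\Delta u^a,\qquad \nabla\cdot u^a=0. \tag{2.2}$$

Solutions with $u^1=\dots=u^m=0$ are exactly the solutions of the Navier–Stokes equations. The system is invariant under rigid motions and under $u\mapsto\lambda u(\lambda x,\lambda^2t)$. By (2.1), it is also invariant under Galilean transformations, in which the constant velocity is added to $u^0$.

We take the scalar product of (2.2) with $u^a$ and sum over $a$. With $|u|^2=\sum_a|u^a|^2$, this gives the local energy identity

$$\partial_t\frac{|u|^2}{2}+\nabla\cdot\Big(\frac12\sum_{a,b,c}c_{abc}(u^a\cdot u^c)u^b+\sum_ap^au^a\Big)=\Delta\frac{|u|^2}{2}-|\nabla u|^2. \tag{2.3}$$

In particular, $\frac{d}{dt}\frac12\|u\|_2^2=-\|\nabla u\|_2^2$.

Put $\omega^a=\nabla\times u^a$. Up to a gradient, the convective term equals $\sum c_{abc}\,\omega^b\times u^c$. Taking the inner product with $\omega^a$, we obtain the helicity law

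$$\frac{d}{dt}\sum_a\int u^a\cdot\omega^a\,dx=-2\sum_a\int\nabla u^a:\nabla\omega^a\,dx. \tag{2.4}$$

**Remark 2.1.** *Let $\varphi_0=1,\varphi_1,\dots,\varphi_m$ be orthonormal random variables, and let $c_{abc}=\mathbb E[\varphi_a\varphi_b\varphi_c]$. Then (2.2) is the Navier–Stokes system for $\sum u^a\varphi_a$, with the convective term projected onto the span of the $\varphi_a$. This is the stochastic Galerkin system of [6].*

*Every tensor (2.1) arises in this way on a finite probability space. Indeed, write its block with indices $\ge1$ as $\sum_jv_j^{\otimes3}$. Take independent centered two-point variables $\zeta_j$ with third moment $1$ and small variance. Then add to $\sum\zeta_jv_j$ an independent symmetric vector that completes the covariance to the identity.*

The main result is as follows.

**Theorem 2.1.** *There exist $m$ and a tensor satisfying (2.1) for which the following statements hold.*

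*(a) There is a smooth $U\ne0$, with $|\nabla^kU(y)|\le C_k(1+|y|)^{-1-k}$ for all $k$, such that*

$$u_*(x,t)=(1-t)^{-1/2}\,U\big(x/\sqrt{1-t}\big)$$

*solves (2.2) for $t<1$.*

*(b) There are divergence-free data $u_0\in C_c^\infty(\mathbb R^3)$ whose smooth finite-energy solution exists exactly on $[0,1)$, and*

$$\sqrt{1-t}\;u\big(\sqrt{1-t}\,\cdot,t\big)\to U\quad\text{in }L^6(\mathbb R^3)\text{ as }t\to1.$$

*In particular, $\|u(t)\|_6$ and $\|u(t)\|_\infty$ tend to infinity.*

## 3. Construction of the self-similar solution

For a constant $\kappa>0$ to be chosen, we solve

$$\mathcal LU^a+\sum_{b,c}c_{abc}(U^b\cdot\nabla)U^c+\nabla P^a=0,\qquad \mathcal L=\frac\kappa2(1+x\cdot\nabla)-\Delta, \tag{3.1}$$

with $\nabla\cdot U^a=0$. Then $\kappa^{-1/2}U(y/\sqrt\kappa)$ is the profile required in Theorem 2.1(a).

### 3.1. Radial equations

Write $r=|x|$, $\xi=x/r$, $\vartheta=r\,d/dr$ and $d\mu=r^4dr$. The formal adjoint of $\vartheta$ in $L^2(d\mu)$ is $-(\vartheta+5)$.

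Let $\phi$ be a spherical harmonic of degree $\ell\in\{1,2\}$, and let $\chi$ be one of degree $2$. With $\nabla_S$ the gradient on the unit sphere, we use the divergence-free fields

$$\mathbf T_\ell[a,\phi]=r\,a(r)\,\xi\times\nabla_S\phi,\qquad \mathbf S[f,\chi]=r\Big(f\chi\,\xi+\frac16(\vartheta+3)f\,\nabla_S\chi\Big).$$

If $\chi=\xi\cdot Q\xi$ with $Q$ symmetric and trace free, then $\mathbf S[f,\chi]=-\frac13\nabla\times(f\,x\times Qx)$. Hence $\mathcal L$ acts on the radial profiles of $\mathbf T_1$, $\mathbf T_2$ and $\mathbf S$, respectively, by

$$L_5=\frac\kappa2(\vartheta+2)-\frac{\vartheta(\vartheta+3)}{r^2},\qquad L_*=L_5+\frac4{r^2},\qquad L_7=\frac\kappa2(\vartheta+2)-\frac{\vartheta(\vartheta+5)}{r^2}.$$

Here the factor $r^{-2}$ is applied last. Note that $L_5(\vartheta+5)=(\vartheta+5)L_7$.

**Lemma 3.1.** *Let $A_i$, $b_i$, $f_k$ be finite families of profiles that define smooth fields of types $\mathbf T_1$, $\mathbf T_2$, $\mathbf S$. Put $n_k=-(\vartheta+5)f_k$. Suppose that*

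$$L_5A_i=(\vartheta+5)\sum_{j,k}\gamma^1_{ijk}A_jf_k, \tag{3.2}$$

$$L_*b_i=\sum_{j,k}\gamma^2_{ijk}\big(b_j\vartheta f_k+b_jf_k-f_k\vartheta b_j\big)+\sum_{j,k}\gamma^3_{ijk}b_jA_k, \tag{3.3}$$

$$2\vartheta L_5n_k=\vartheta\sum_{i,j}\gamma^1_{ijk}A_iA_j+(3\vartheta+8)\sum_{i,j}\gamma^2_{ijk}b_ib_j, \tag{3.4}$$

*where $\gamma^1,\gamma^2$ are symmetric and $\gamma^3$ is antisymmetric in $(i,j)$. Then these fields, together with $U^0=0$, solve (3.1) for a tensor satisfying (2.1).*

*Proof.* **The fields and the tensor.** As components $U^a$, $a\ge1$, we take constant multiples of

$$\mathbf T_1[A_i,\phi_\alpha],\qquad \mathbf T_2[b_i,\phi_\alpha],\qquad \mathbf S[f_k,\chi_\alpha],$$

where the harmonics run over orthonormal bases. Integration by parts gives

$$\int\Big(f\tilde f+\frac16(\vartheta+3)f\,(\vartheta+3)\tilde f\Big)d\mu=\frac16\int n\tilde n\,d\mu,\qquad \tilde n=-(\vartheta+5)\tilde f.$$

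So we can choose the three multiples such that the $L^2$ pairings with test fields of the same type, summed over $\alpha$, are $\int A\tilde A\,d\mu$, $\int b\tilde b\,d\mu$ and $\int n\tilde n\,d\mu$.

For indices $\ge1$, the tensor $c$ has three blocks, each extended by symmetry. Up to nonzero constant factors, they are

- $\gamma^1_{ijk}\int_{S^2}\phi_\alpha\phi_\beta\chi_\gamma$ on $(\mathbf T_1,\mathbf T_1,\mathbf S)$;
- $\gamma^2_{ijk}\int_{S^2}\phi_\alpha\phi_\beta\chi_\gamma$ on $(\mathbf T_2,\mathbf T_2,\mathbf S)$;
- $\gamma^3_{ijk}\int_{S^2}\{\phi_\alpha,\phi_\beta\}\phi_\gamma$ on $(\mathbf T_2,\mathbf T_2,\mathbf T_1)$.

Here $\{\cdot,\cdot\}$ is the Poisson bracket of the sphere. Each angular tensor is nonzero, and each block is symmetric in its first two slots.

The three types of fields are inequivalent irreducible representations of $O(3)$, and the blocks are invariant. By the toroidal–poloidal decomposition, a divergence-free field that transforms under one of these representations is of the corresponding type. By Schur's lemma, it therefore suffices to verify

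$$\sum_a\int\mathcal LU^a\cdot\tilde U^a\,dx=\sum_{a,b,c}c_{abc}\int U^b\otimes U^c:\nabla\tilde U^a\,dx, \tag{3.5}$$

where $\tilde U$ has the same angular form as $U$ and has profiles in $C_c^\infty(0,\infty)$.

**The first two blocks.** Let $\lambda=\ell(\ell+1)$, $Y=\xi\times\nabla_S\phi$ and $\tau=\int_{S^2}\phi^2\chi$. Integration by parts on the sphere gives

$$\int_{S^2}\chi|Y|^2=(\lambda-3)\tau,\qquad \int_{S^2}\nabla_S^2\chi(\nabla_S\phi,\nabla_S\phi)=9\tau.$$

Moreover, $\nabla_S^2\chi(Y,Y)=-6\chi|Y|^2-\nabla_S^2\chi(\nabla_S\phi,\nabla_S\phi)$. For $u=\mathbf T_\ell[a,\phi]$, $\tilde u=\mathbf T_\ell[\tilde a,\phi]$ and $v=\mathbf S[f,\chi]$, with one profile compactly supported, it follows that

$$\int(u\cdot\nabla v)\cdot\tilde u=-\int(u\cdot\nabla\tilde u)\cdot v=\tau\int a\tilde a\Big[(\lambda-3)f-\Big(\lambda-\frac32\Big)(\vartheta+3)f\Big]d\mu, \tag{3.6}$$

$$\int(v\cdot\nabla\tilde u)\cdot u=\frac{\lambda-3}{2}\,\tau\int f\,(a\vartheta\tilde a-\tilde a\vartheta a)\,d\mu. \tag{3.7}$$

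For (3.7), we antisymmetrize in $u,\tilde u$, after which only the radial derivative remains. The first two angular tensors are symmetric in $(\alpha,\beta)$, so polarization in $\phi$ determines all the terms needed in (3.5).

A toroidal test field receives (3.7) minus (3.6). After we remove the derivative from $\tilde a$, its coefficient is

$$(\vartheta+5)(af)\quad(\ell=1),\qquad 3(a\vartheta f+af-f\vartheta a)\quad(\ell=2).$$

A poloidal test field receives (3.6), and the coefficient of its profile is

$$\tfrac12\vartheta(a\tilde a)\quad(\ell=1),\qquad \tfrac32(3\vartheta+8)(a\tilde a)\quad(\ell=2).$$

The left side of (3.5) contributes $\int\tilde n\,L_5n\,d\mu=\int\tilde f\,\vartheta L_5n\,d\mu$. Within each block, the sum over the angular indices gives the same positive factor in both tests. We absorb this factor, and the factor $3$, into $c$.

**The third block.** Let $u_1,u_2,u_3$ be toroidal, with profiles $a_i$, harmonics $\phi_i$ and eigenvalues $\lambda_i$. The vorticity form of the Euler equations on the sphere gives, with a fixed sign,

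$$\int(u_1\otimes u_2+u_2\otimes u_1):\nabla u_3=\pm(\lambda_1-\lambda_2)\int_{S^2}\{\phi_1,\phi_2\}\phi_3\int a_1a_2a_3\,d\mu.$$

Thus the third block contributes the last term of (3.3), since $6-2\ne0$. It contributes nothing to (3.2), since $6-6=0$. This proves (3.5).

**The index zero.** We set $c_{0bc}=\delta_{bc}$ and $U^0=0$, which leaves the other equations unchanged. The tensor field $\sum_bU^b\otimes U^b$ is $O(3)$-invariant. Its divergence is therefore radial, and hence a gradient. So the equation for $U^0$ holds as well. □

### 3.2. Auxiliary variables

We define

$$s=\frac1{1+r^2},\qquad \sigma=\sqrt{1-s},\qquad \mathcal P_N=\operatorname{span}\{s,s^2,\dots,s^N\}.$$

The powers of $s$ are the auxiliary variables. Differentiating their definition closes the system, because

$$\vartheta s=-2s(1-s),\qquad \vartheta\sigma=s\sigma,\qquad r^{-2}=\frac{s}{1-s}.$$

In particular, $L_5$ and $L_7$ map $\mathcal P_N$ into $s\mathcal P_{N+1}$, and $L_*$ maps $\sigma\mathcal P_N$ into $\sigma s\mathcal P_{N+1}$.

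We have $(\vartheta+5)s^k=(5-2k)s^k+2ks^{k+1}$. Hence there is a unique linear functional $\mathcal I$ on $s\mathbb R[s]$ that vanishes on $(\vartheta+5)(s\mathbb R[s])$ and equals $\int h\,d\mu$ for $h\in s^3\mathbb R[s]$. It satisfies

$$\mathcal I(s^{k+1})=\frac{2k-5}{2k}\,\mathcal I(s^k),\qquad \mathcal I(s^3\varphi^2)>0\quad\text{for }0\ne\varphi\in\mathbb R[s]. \tag{3.8}$$

For a large integer $D$, we put

$$W=(\vartheta+5)\mathcal P_{D-1}=\mathcal P_D\cap\ker\mathcal I,\qquad W'=\{p\in\mathcal P_{D-1}:\ \mathcal I(p)=\mathcal I(sp)=0\},\qquad \mathcal B=\sigma\mathcal P_D.$$

Thus $p\in W'$ implies $p,sp\in W$. The profiles will be bases

$$A_i=(\vartheta+5)g_i\ \text{ of }W,\qquad b_i\ \text{ of }\mathcal B,\qquad f_k\ \text{ of }\mathcal P_{D+2}.$$

Since $\sigma=r\sqrt s$, the resulting fields are polynomials in $x$ and $\sqrt s$. They are smooth and have the decay stated in Theorem 2.1(a).

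We encode the unknown coefficients in three kernels:

$$K_1=\sum\gamma^1_{ijk}A_i(s_1)A_j(s_2)f_k(s_3)\in \operatorname{Sym}^2W\otimes\mathcal P_{D+2},$$

$$K_2=\sum\gamma^2_{ijk}b_i(s_1)b_j(s_2)f_k(s_3)\in \operatorname{Sym}^2\mathcal B\otimes\mathcal P_{D+2},$$

$$K_3=\sum\gamma^3_{ijk}b_i(s_1)b_j(s_2)A_k(s_3)\in \Lambda^2\mathcal B\otimes W.$$

Every element of these three spaces corresponds to an admissible array. We also set

$$J(s_1,s)=\sum A_i(s_1)L_7g_i(s),\qquad N(s_1,s)=\sum b_i(s_1)L_*b_i(s),\qquad M(s,s_3)=2\sum f_k(s_3)L_5n_k(s).$$

Let $\mathcal X=s^2s_3\,\mathbb R[s,s_3]$ and $\eta=s-s_3$. We write $\vartheta_2,\vartheta_3,\vartheta_s$ for $\vartheta$ acting on $s_2,s_3,s$. By the linear independence of the bases, (3.2)–(3.4) hold if, for some $X\in\mathcal X$,

$$K_1(s_1,s,s)=J(s_1,s), \tag{3.9}$$

$$K_1(s,s,s_3)=M-(3\vartheta_s+8)X,\qquad K_2(s,s,s_3)=\vartheta_sX, \tag{3.10}$$

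$$\big[(\vartheta_3+1-\vartheta_2)K_2+K_3\big](s_1,s,s)=N(s_1,s). \tag{3.11}$$

This is an interpolation problem, and we prepare it with three lemmas. From now on, $C$ denotes constants independent of $D$, and a product of two spaces means the span of the products.

**Lemma 3.2.** *For large $D$, we have $W'W'=s\mathcal P_{2D-3}$.*

*Proof.* By (3.8), the functionals $\mathcal I$ and $\mathcal I(s\,\cdot)$ are independent on $\operatorname{span}\{s^3,s^4\}$. So for $1\le a\le D-1$ there is $\pi_a\in W'$ with $\pi_a-s^a\in\operatorname{span}\{s^3,s^4\}$.

If $10\le n\le2D-2$, then $s^n-\pi_{\lceil n/2\rceil}\pi_{\lfloor n/2\rfloor}$ is divisible by $s^2$ and has degree less than $n$. By induction, it remains to treat $h=s^2,\dots,s^9$.

The recursion in (3.8) shows that

$$p_1=s(3+8s+24s^2),\qquad p_2=s^2(1+12s-48s^2)$$

belong to $W'$. The polynomials $p_1/s$ and $p_2/s$ are coprime, since the first has no real root and the second has only real roots. Hence $h=p_1q_1+p_2q_2$ with $q_1,q_2\in s\mathbb R[s]$.

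For any polynomial $z$, we may replace $(q_1,q_2)$ by $(q_1+zp_2,\,q_2-zp_1)$. The polynomials $p_1,sp_1,p_2,sp_2$ are linearly independent. By (3.8), so are the four functionals $z\mapsto\mathcal I(zs^jp_i)$, where $j=0,1$ and $i=1,2$. We can therefore arrange $\mathcal I(q_i)=\mathcal I(sq_i)=0$. The degrees involved do not depend on $D$, so $q_1,q_2\in W'$ for large $D$. □

For $X\in\mathcal X$, define

$$E[X]=\Big[\big(\vartheta_3+1-\tfrac12\vartheta_s\big)\vartheta_sX\Big](s,s)\in s^3(1-s)\mathbb R[s].$$

If $x_j=(\vartheta_s^jX)(s,s)$, then

$$E[X]=(\vartheta+1)x_1-\tfrac32x_2. \tag{3.12}$$

**Lemma 3.3.** *(i) For every $H\in\mathcal X$, there is $X\in\mathcal X$ with $(3\vartheta_s+8)X\equiv H \pmod{\eta^2}$. Its total degree exceeds the larger of the degrees of $H(s,s)$ and $(\partial_sH)(s,s)$ by at most $C$.*

*(ii) Let $h\in s^5(1-s)^2\mathbb R[s]$ and $\mathcal I(h)=0$. Then there is $X\in\mathcal X$, of total degree at most $\deg h+C$, such that $(3\vartheta_s+8)X\equiv0\pmod{\eta^2}$ and $E[X]=h$.*

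*Proof.* We take $X=s^2s_3Y$, where $Y=y_0+y_1\eta+y_2\eta^2$ and the $y_j$ are polynomials in $s_3$. Put $w=-6s(1-s)$.

(i) We have $(3\vartheta_s+8)X=s^2s_3(w\partial_s+v)Y$ with $v=12s-4$. Let $h_0,h_1$ be the value and the $s$-derivative of $H/(s^2s_3)$ on the diagonal. We must solve

$$wy_1+vy_0=h_0,\qquad 2wy_2+(24s-10)y_1+12y_0=h_1.$$

Neither $v$ nor $24s-10$ vanishes at the roots $0,1$ of $w$. Choose a linear $y_0$ with $vy_0=h_0$ at these roots, and solve the first equation for $y_1$.

The substitution $(y_0,y_1)\mapsto(y_0+wz,\,y_1-vz)$ preserves the first equation. A suitable linear $z$ makes $(24s-10)y_1+12y_0=h_1$ at $0$ and $1$. The second equation then determines $y_2$.

(ii) The operator $\vartheta+5$ preserves $s^5(1-s)^2\mathbb R[s]$ and raises degrees by exactly one. Its range in this space thus has codimension one, and so equals the kernel of $\mathcal I$. Write $h=(\vartheta+5)z$ with $z\in s^3w^2\mathbb R[s]$.

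With $*$ denoting fixed polynomials, we have

$$x_0=s^3y_0,\qquad x_1=s^3\big(\tfrac13wy_1+*\,y_0\big),\qquad x_2=s^3\big(\tfrac29w^2y_2+*\,wy_1+*\,y_0\big).$$

Hence $x_0,x_1,x_2$ can be prescribed freely in $s^3w^2\mathbb R[s]$. We take

$$(x_0,x_1,x_2)=\big(-\tfrac38z,\ z,\ -\tfrac83z\big).$$

Then $3x_1+8x_0=3x_2+8x_1=0$, which is the required congruence. By (3.12), $E[X]=(\vartheta+5)z=h$. □

The next lemma is what allows the quadratic energy to be positive definite.

**Lemma 3.4.** *There is $\kappa>0$ with the following property for all large $D$. For every $e\in s^3(1-s)\mathbb R[s]$, the space $\mathcal B$ has a basis $b_i$ such that*

$$h=\sum_ib_iL_*b_i-e$$

*belongs to $s^5(1-s)^2\mathbb R[s]$ and satisfies $\mathcal I(h)=0$.*

*Proof.* For $b\in\mathcal B$, we have $bL_*b\in s^3(1-s)\mathbb R[s]$. Let $q_1(b),\dots,q_4(b)$ be its coefficient of $s^3$, its coefficient of $s^4$, its $s$-derivative at $1$, and its image under $\mathcal I$. We must show that $\sum_i(q_1,\dots,q_4)(b_i)$ takes every value in $\mathbb R^4$.

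As the basis varies, $\sum b_i\otimes b_i$ runs over all positive definite tensors. The attainable values therefore form a convex cone. If this cone is not $\mathbb R^4$, some nontrivial combination $\sum\lambda_jq_j$ is positive semidefinite on $\mathcal B$. We exclude this in three steps.

First let $b\in\sigma s^3(1-s)\mathbb R[s]$. Then $q_1=q_2=q_3=0$, and

$$q_4(b)=\int\Big(b_r^2+\frac{4b^2}{r^2}\Big)d\mu-\frac\kappa4\int b^2\,d\mu.$$

The ratio of the two integrals is unbounded along $b=\sigma s^k(1-s)$, because these functions concentrate at $r=0$. Fix $\kappa/4$ strictly between two values of the ratio. For large $D$, the form $q_4$ takes both signs on this part of $\mathcal B$. Hence $\lambda_4=0$.

Next let $b=\sigma\beta$ with $\beta\in s^3\mathbb R[s]$. Then $q_1=q_2=0$. Near the origin, $b=r(\alpha_0+\alpha_1r^2+\dots)$, where $\alpha_0,\alpha_1$ are arbitrary. We find

$$q_3=-\alpha_0\big(\tfrac32\kappa\alpha_0-14\alpha_1\big),$$

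which takes both signs. Hence $\lambda_3=0$.

Finally let $\beta=\beta_1s+\beta_2s^2+\beta_3s^3$. Then

$$q_1=-\kappa\beta_1\beta_2+(\text{a multiple of }\beta_1^2),\qquad q_2=-2\kappa\beta_1\beta_3+(\text{a form in }\beta_1,\beta_2).$$

Varying $\beta_3$ gives $\lambda_2=0$. Varying $\beta_2$ then gives $\lambda_1=0$. □

### 3.3. Energy-preserving quadratization

We now solve the interpolation problem.

**Theorem 3.5.** *Let $\kappa$ be as in Lemma 3.4, and let $D$ be large. For any bases $A_i$ of $W$ and $f_k$ of $\mathcal P_{D+2}$, there are a basis $b_i$ of $\mathcal B$ and kernels $K_1,K_2,K_3,X$ that satisfy (3.9)–(3.11).*

*Proof.* **Step 1: equation (3.9).** We have $J\in W\otimes s\mathcal P_D$. By Lemma 3.2,

$$J(s,s)\in s^2\mathcal P_{2D-1}=W'W'\mathcal P_3.$$

So there is $\hat K\in\operatorname{Sym}^2W'\otimes\mathcal P_3$ with $\hat K(s,s,s)=J(s,s)$. The remainder

$$\hat J(s_1,s)=J(s_1,s)-\hat K(s_1,s,s)$$

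lies in $W\otimes s\mathcal P_{D+1}$ and vanishes on the diagonal.

The elements $a_1=s(3+2s)$ and $a_2=s^2(1+4s)$ belong to $W$, and their greatest common divisor is $s$. Choose polynomials $z_1,z_2$ of degree at most one with $z_1a_1+z_2a_2=s$, and put

$$K^0=\hat K+\sum_{i=1}^2\frac{z_i(s_3)}{s_3}\Big[\hat J(s_1,s_3)a_i(s_2)+\hat J(s_2,s_3)a_i(s_1)\Big].$$

Then $K^0\in\operatorname{Sym}^2W\otimes\mathcal P_{D+2}$ and $K^0(s_1,s,s)=J(s_1,s)$.

**Step 2: the choice of $X$ and of the $b_i$.** Let $H=M-K^0(s,s,s_3)\in\mathcal X$. On the diagonal, the value and the $s$-derivative of $K^0(s,s,s_3)$ are $J(s,s)$ and $2(\partial_{s_1}J)(s,s)$. Hence Lemma 3.3(i) gives $X_0$, of total degree at most $2D+C$, with $(3\vartheta_s+8)X_0\equiv H\pmod{\eta^2}$.

The polynomial $X_0$ does not depend on the $b_i$. We choose the $b_i$ by Lemma 3.4 with $e=E[X_0]$, and we apply Lemma 3.3(ii) to the resulting $h$. Adding the polynomial obtained there to $X_0$, we get $X\in\mathcal X$, of total degree at most $2D+C$, such that

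$$(3\vartheta_s+8)X\equiv H\pmod{\eta^2},\qquad E[X]=N(s,s). \tag{3.13}$$

These two conditions are unchanged if we add an element of $\eta^3\mathcal X$ to $X$. Modulo $\eta^3$, the homogeneous polynomials of a given degree in $(s,s_3)$ are spanned by any three consecutive monomials. We apply this to each homogeneous part of $X/(s^2s_3)$. We may thus assume that

$$\deg_sX\le2D-1,\qquad \deg_{s_3}X\le C. \tag{3.14}$$

**Step 3: equations (3.10).** By (3.13) and (3.14), for large $D$,

$$H-(3\vartheta_s+8)X=\eta^2Z,\qquad Z\in s\mathcal P_{2D-3}\otimes\mathcal P_D.$$

By Lemma 3.2, there is $\tilde Z\in\operatorname{Sym}^2W'\otimes\mathcal P_D$ with $\tilde Z(s,s,s_3)=Z(s,s_3)$. Put

$$K_1=K^0+(s_1-s_3)(s_2-s_3)\tilde Z.$$

Since $W'+sW'\subset W$, this kernel lies in $\operatorname{Sym}^2W\otimes\mathcal P_{D+2}$. The added term vanishes when $s_2=s_3$, so (3.9) holds. The first equation in (3.10) holds by construction.

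As a function of $s$, the polynomial $\vartheta_sX$ belongs to $(1-s)s\mathcal P_{2D-1}=\mathcal B\mathcal B$. We choose any $K_2\in\operatorname{Sym}^2\mathcal B\otimes\mathcal P_C$ with $K_2(s,s,s_3)=\vartheta_sX$.

**Step 4: equation (3.11).** Let

$$F(s_1,s)=N(s_1,s)-\big[(\vartheta_3+1-\vartheta_2)K_2\big](s_1,s,s)\ \in\ \mathcal B\otimes\sigma s\mathcal P_{D+C}.$$

The symmetry of $K_2$ and (3.13) give $F(s,s)=N(s,s)-E[X]=0$. Hence $F$ is divisible by $s_1-s$, and the quotient lies in $\sigma\mathcal P_{D-1}\otimes\sigma s\mathcal P_{D+C}$.

For large $D$, Lemma 3.2 gives $\sigma s\mathcal P_{D+C}\subset\sigma W'W'\subset W'\mathcal B$. We can therefore write

$$F=(s_1-s)\sum_\nu p_\nu(s_1)\,q_\nu(s)\,\beta_\nu(s),\qquad p_\nu\in\sigma\mathcal P_{D-1},\quad q_\nu\in W',\quad \beta_\nu\in\mathcal B.$$

We define

$$K_3=\sum_\nu q_\nu(s_3)\Big[(s_1-s_3)p_\nu(s_1)\beta_\nu(s_2)-(s_2-s_3)p_\nu(s_2)\beta_\nu(s_1)\Big].$$

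Then $K_3\in\Lambda^2\mathcal B\otimes W$ and $K_3(s_1,s,s)=F(s_1,s)$. This is (3.11). □

Theorem 3.5 and Lemma 3.1 prove Theorem 2.1(a).

**Remark 3.1.** *The three families play different roles. The fields $\mathbf T_1$ drive the poloidal fields. The fields $\mathbf T_2$ provide a second coupling to them, which leaves the radial transport of energy adjustable through $X$. The kernel $K_3$ is a Coriolis coupling. It rotates the fields $\mathbf T_2$ into one another and does no work.*

## 4. Blow-up from compactly supported data

The profile decays only like $|y|^{-1}$, so $u_*$ has infinite energy. We remove its tail by the usual method of finite-codimensional stability, for which we give the details.

*Proof of Theorem 2.1(b).* **The rescaled solution map.** Let $\mathcal H$ be the space of $(m+1)$-tuples of divergence-free fields in $L^6(\mathbb R^3)$. Let $\mathbb P$ be the Leray projection, and put

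$$\mathfrak B(u,v)^a=\frac12\,\mathbb P\,\nabla\cdot\sum_{b,c}c_{abc}\big(u^b\otimes v^c+v^c\otimes u^b\big).$$

The field $u=u_*+v$ is a mild solution of (2.2) precisely when

$$v(t)=e^{t\Delta}v_0-\int_0^te^{(t-t')\Delta}\big[2\mathfrak B(u_*,v)+\mathfrak B(v,v)\big](t')\,dt'. \tag{4.1}$$

The kernel $G_t$ of $e^{t\Delta}\mathbb P\nabla\cdot$ satisfies $|G_t(x)|\le C(\sqrt t+|x|)^{-4}$, and

$$\|G_t\|_1\le Ct^{-1/2},\qquad \|G_t\|_{6/5}\le Ct^{-3/4},\qquad \|G_t(\cdot+z)-G_t\|_1\le C|z|^{1/2}t^{-3/4}. \tag{4.2}$$

Since $u_*$ is bounded for $0\le t\le\frac34$, the linear part of (4.1) is a weakly singular Volterra equation, and it is uniquely solvable. By (4.2) and the implicit function theorem, $v_0\mapsto v$ is a $C^1$ map from a neighborhood of $0$ in $\mathcal H$ to $C([0,\frac34];\mathcal H)$. Define

$$\Phi(v_0)(y)=\tfrac12\,v\big(\tfrac y2,\tfrac34\big).$$

Both (2.2) and $u_*$ are invariant under the corresponding rescaling. As long as the iterates remain small, the solution therefore continues, and $\Phi^n(v_0)$ is the rescaled perturbation at time $1-4^{-n}$.

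**The linearization.** The derivative $\Lambda=D\Phi(0)$ is the sum of two operators. The first comes from the heat semigroup and has norm at most $2^{-1/2}$.

The second comes from the integral containing $\mathfrak B(u_*,v)$, and it is compact. Indeed, the last estimate in (4.2) gives equicontinuity under translations. The decay of $u_*$ and of $G_t$ gives uniformly small tails. So the Kolmogorov–Riesz criterion applies.

Choose $\varrho\in(2^{-1/2},1)$ such that the spectrum of $\Lambda$ does not meet the circle $|z|=\varrho$. Let $\Pi_s$ and $\Pi_u$ be the spectral projections for the interior and the exterior of this circle. The projection $\Pi_u$ has finite rank.

**The stable manifold.** Put $R=\Phi-\Lambda$. Its Lipschitz constant on a ball about $0$ tends to zero with the radius. For small $\zeta\in\Pi_s\mathcal H$, the equations

$$w_n=\Lambda^n\zeta+\sum_{k<n}\Lambda^{n-1-k}\Pi_sR(w_k)-\sum_{k\ge n}\Lambda^{n-1-k}\Pi_uR(w_k),\qquad n\ge0,$$

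define a contraction on a small ball in the norm $\sup_n\varrho^{-n}\|w_n\|_6$. The fixed point is an orbit of $\Phi$ that tends to zero. Its initial point is $w_0=\zeta+\psi(\zeta)$, where $\psi$ takes values in $\Pi_u\mathcal H$ and $\psi(0)=0$. The Lipschitz constant of $\psi$ is arbitrarily small near $0$.

**The initial data.** Divergence-free test fields are dense in $\mathcal H$. Choose a finite-dimensional space $\mathcal E$ of such fields that $\Pi_u$ maps isomorphically onto $\Pi_u\mathcal H$. Then choose a divergence-free test field $\bar u$ sufficiently close to $U$ in $\mathcal H$. By the contraction principle, the equation

$$\Pi_u(\bar u-U+e)=\psi\big(\Pi_s(\bar u-U+e)\big)$$

has a small solution $e\in\mathcal E$. Set $u_0=\bar u+e\in C_c^\infty$.

Then $\Phi^n(u_0-U)\to0$, so the mild solution exists in $C([0,1);L^6)$. The continuity of $v_0\mapsto v$ extends the convergence from the times $1-4^{-n}$ to all $t\to1$. In particular,

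$$\|u(t)\|_6=(1-t)^{-1/4}\big(\|U\|_6+o(1)\big).$$

The local smooth solution in $H^k$ agrees with this mild solution. It satisfies

$$\frac d{dt}\|\nabla u\|_2^2\le C\|u\|_6^4\,\|\nabla u\|_2^2,$$

so it remains smooth, with finite energy, on all of $[0,1)$. Finally, $\|u\|_6\le\|u\|_2^{1/3}\|u\|_\infty^{2/3}$ and the energy law show that $\|u(t)\|_\infty\to\infty$. □

## 5. Conclusions and remarks

We have constructed a system of coupled Navier–Stokes equations in three dimensions that (i) keeps the local convective term, the pressure and the full viscosity; (ii) keeps the local energy identity, the helicity law and Galilean invariance; and (iii) blows up without forcing from smooth, compactly supported data. Hence no argument that applies to all systems (2.1)–(2.2) can prove global regularity. Also, the theorem of Tsai [19] does not extend to these systems.

The result does not decide the regularity problem for a single fluid, which is the case $m=0$. For a general tensor $c$, the product $e_be_c=\sum_ac_{abc}e_a$ on $\mathbb R^{m+1}$ is commutative but not associative. There are then no particle paths, and the maximum principle for the head pressure used in [11, 19] is not available.

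Our construction has $m=13D+7$ for a large $D$ that we have not optimized. We do not know the smallest possible $m$, nor whether the blow-up can be made stable.
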